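\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\H{\mathbb H}
\def\Or{\mathcal O}
\def\Br{\mathcal B}
\def\Nr{\mathcal N}
\def\Ar{\mathcal A}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\eps}{\varepsilon}
\newcommand{\sig}{\sigma}

\title[Blow-up and non-uniqueness of the equilibrium]{Blow-up and non-uniqueness of the equilibrium for the $3D$ stochastic Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract}:
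We consider the three dimensional periodic Navier--Stokes equations with a state dependent Wiener noise and no deterministic force. We construct a covariance for which every strong solution blows up in finite time almost surely. It is bounded, continuous, regular in space, uniformly non degenerate and arbitrarily close to a constant one. For the same noise, two sequences of Galerkin approximations give weak solutions which converge exponentially fast to two different equilibria. In particular, uniqueness in law fails for every initial datum. The proof starts from the singular solution of the forced deterministic equations constructed by OpenAI.

\medskip

\noindent\textbf{Key words}: Stochastic Navier--Stokes equations, blow-up, uniqueness in law, invariant measure, exponential mixing, Galerkin approximation, controlled diffusion.

\section*{Introduction}

This article deals with an incompressible fluid on the torus $\T^3=(\R/2\pi\mathbb Z)^3$, stirred by a centered random force which is white in time. The velocity $X$ and the pressure $p$ solve
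$$
\left\{
\begin{array}{l}
dX-\Delta X\,dt+(X,\nabla)X\,dt+\nabla p\,dt=\phi(X)\,dW,\\[3pt]
\operatorname{div}X=0,\qquad X(0)=x.
\end{array}
\right.
$$

When $\phi$ is bounded and continuous, Galerkin approximations provide global weak solutions \cite{FG}. In finite dimension, a continuous non degenerate covariance implies uniqueness in law \cite{SV}, and it has long been hoped that a non degenerate noise would play the same role here. This program produced Markov families of solutions with the strong Feller property \cite{DPD}, \cite{DO}, \cite{FR}. Odasso \cite{O} then proved that each limit of Galerkin approximations converges exponentially fast to an equilibrium. He left open whether two such limits have the same equilibrium \cite[\S1.3]{O}. For additive noise, Romito \cite{R1} related this question to well-posedness. Three problems remained: whether singularities occur, whether the law of the solution is unique, and whether the equilibrium is unique.

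We show that regularity and non degeneracy of the noise neither prevent singularities nor ensure either kind of uniqueness. We perturb the basic example of \cite{O}, an additive noise, by an arbitrarily small state dependent term. For the resulting equation, \emph{every strong solution blows up almost surely}. Moreover, \emph{from every initial datum, Galerkin approximations have two limits with different equilibria}. The noise satisfies the upper and lower bounds of \cite{O} and is smooth on $H^1$. Its derivative is bounded on the balls of $H^1$, but we claim no global bound. The additive case and the globally Lipschitz case remain open.

Earlier negative results are of a different nature. Convex integration gives non-uniqueness in law and of stationary solutions, but outside the energy class \cite{HZZ1}, \cite{HZZ2}. In the energy class, the examples of \cite{BJLZ}, \cite{HZZ3} rest on \cite{ABC} and need an additional force which is singular at the initial time. The unforced deterministic examples \cite{HWY}, \cite{HQSZ} start from special singular data. Almost sure blow-up was known for a dyadic model \cite{R2}. In the opposite direction, strong transport noise prevents blow-up with high probability \cite{FL}, \cite{Ag}.

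Our starting point is the blow-up with a smooth deterministic force obtained by OpenAI \cite{OAI}, in the presentation of Lei and Ren \cite{LR1}, \cite{LR2}. (An unforced example has been announced by Alp\"oge and Buckmaster, see \cite[\S1.3]{LR3}.) Such a result gives one trajectory, with no stability. A support theorem then shows that large norms have positive probability, but it gives no blow-up.

The first idea is that a weak martingale can both stabilize this trajectory and replace its force. We use a rank one noise pointing along the small scale part of the error. A concave function of the error then decreases on average, as in classical stabilization by noise \cite{Kh}, \cite{GV}. The large scales cannot be controlled in this way, but their main effect is to translate the singularity. To obtain a noise which depends only on the state, we minimize over time and translations, and we smooth the resulting feedback by Krylov's method \cite{Kr}.

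The second idea is to let the singularity reveal the level of truncation. We add a sequence of relays, one in each dyadic shell, which work only when the enstrophy is large. A signal is emitted in the last shell of the approximation if the index of that shell is even, and it travels down to a fixed shell. Non-uniqueness caused by infinitely many scales in a covariance is in the spirit of Nadirashvili's example \cite{Na}, in which the covariance is discontinuous.

\section{Preliminaries and main result}

\subsection{Weak and strong solutions}

Let $H$ be the space of square integrable divergence free fields on $\T^3$ with zero mean, with norm $\abs\cdot$ and inner product $(\cdot,\cdot)$. The $L^p$ norm is $\abs\cdot_p$. Let $\pi$ be the projector onto $H$. We set $A=-\Delta$, $B(u,v)=\pi((u,\nabla)v)$, $B(u)=B(u,u)$ and
$$
\H_s=\mathcal D(A^{s/2}),\quad \norm x_s=|A^{s/2}x|,\quad V=\H_1,\quad\norm x=\norm x_1.
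$$
We fix a real trigonometric eigenbasis $(e_i)$ of $A$, with eigenvalues $\lambda_i\geq1$. The projector onto the modes with $\lambda_i\le N^2$ is $P_N$. We write $Q_N=I-P_N$ and $P_\infty=I$. Recall that
\begin{equation}\label{B}
\abs{B(x)}\le C\norm x^{3/2}\norm x_2^{1/2},\qquad \norm{B(x,y)}\le C\norm x_2\norm y_2.
\end{equation}

With $W$ a cylindrical Wiener process on $H$, the equation reads
\begin{equation}\label{NS}
dX+AX\,dt+B(X)\,dt=\phi(X)\,dW,\qquad X(0)=x,
\end{equation}
and its Galerkin approximations $X_N=X_N(\cdot,x)$ solve
\begin{equation}\label{Gal}
dX_N+AX_N\,dt+P_NB(X_N)\,dt=P_N\phi(X_N)\,dW,\qquad X_N(0)=P_Nx.
\end{equation}
All our coefficients $\phi$ are bounded and continuous from $H$ to the Hilbert--Schmidt space $\mathcal L_2(H;V)$, and Lipschitz on the balls of $V$. We use two standard facts.

First, the laws of $(X_N)_N$ are tight in $L^2_{\rm loc}(\R^+;H)\cap C(\R^+;\H_{-3})$. Each limit point is a \emph{weak solution}, that is, a martingale solution of \eqref{NS} with paths in $L^\infty_{\rm loc}(\R^+;H)\cap L^2_{\rm loc}(\R^+;V)$. Stationary solutions of \eqref{Gal} give stationary weak solutions in the same way \cite{FG}.

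Second, for $x\in V$ there is a unique maximal \emph{strong solution}, continuous in $V$ and locally square integrable in $\H_2$ on a random interval $[0,\tau)$. On $\{\tau<\infty\}$ it satisfies $\sup_{t<\tau}\norm{X(t)}=\infty$. This follows by truncation, see \cite{GZ}. We denote it by $X_\infty(\cdot,x)$.

\subsection{A singular solution of the forced equation}

The next statement is all that we borrow from the deterministic theory.

\begin{Theorem}[\cite{OAI}, \cite{LR1}, \cite{LR2}]\label{ThU}
There is a smooth divergence free field $U$ on $[0,1)\times\T^3$, with zero mean, such that:
\begin{itemize}
\item[i)] $f=\partial_tU+AU+B(U)$ and all its space derivatives are bounded;
\item[ii)] $\abs{U(t,\xi)}\le C\left(\abs\xi+\sqrt{1-t}\right)^{-1-\kappa}$, where $\kappa=1/90$;
\item[iii)] the weak limit $U(1)$ of $U(t)$ in $H$ does not belong to $V$.
\end{itemize}
\end{Theorem}

The result is not displayed in this form in the references, so we explain how it is read from them. By \cite[Theorem 1.1]{LR2}, there is a compactly supported solution $u$ on $[0,1)\times\R^3$, at rest for small times, whose force is in $C_c^\infty$. A parabolic rescaling around $(1,0)$ puts it on $\T^3$ and gives i). It remains bounded away from $(1,0)$; see \cite[Theorem 3.1(ii)]{OAI} and \cite[\S1]{CIV}.

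Near $(1,0)$, use cylindrical coordinates $(r,\theta,z)$ and the scale $\lambda$ defined by $\lambda^2-z^2\lambda^{2\delta}=1-t$, where $0<\delta<1/200$. For $r\geq C\lambda$, the field $u$ is the explicit swirl
$$
cr^{-1-\delta}H_\delta(4(1-t)/r^2)\,e_\theta,\qquad 0<H_\delta\le H_\delta(0)=1,
$$
by \cite[\S1.1(vi) and Theorem 1.1(ii)]{LR2}. Hence $u(1)\notin L^6$, which gives iii).

For $r\le C\lambda$, one has $\abs u\le C\lambda^{-1-\delta}$. For the axisymmetric background this is \cite[\S1.1(ii)]{LR2}. The pulses added to it have size $\lambda^{-1-\delta/2}$ up to logarithms, and the subsequent corrections are smaller; see \cite[\S1.3]{LR2} and \cite[\S9]{OAI}. This last bound belongs to the construction and not to the statement of the main theorem there. We quote it and do not reprove it. Since $\lambda\geq\max(\sqrt{1-t},\abs z^{1/(1-\delta)})$ and $(1+\delta)/(1-\delta)<1+\kappa$, we obtain ii).

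\subsection{Blow-up and convergence to two equilibria}

We set $\phi_0=A^{-3/2}$ and $\eps=1/300$. The total variation norm is $\norm\nu_{var}=\sup_\Gamma\abs{\nu(\Gamma)}$. Our main result, proved in section 5, is the following.

\begin{Theorem}\label{Th}
For any $\eta,R>0$, there is a continuous map $\phi:H\to\mathcal L_2(H;\H_{1+\eps})$ with the following properties.
\begin{itemize}
\item[a)] For any $x\in H$,
$$
\abs{\phi(x)-\phi_0}_{\mathcal L_2(H;\H_{1+\eps})}\le\eta,\quad
\phi(x)\phi(x)^*\geq\phi_0^2,\quad
\abs{\phi(x)^{-1}}_{\mathcal L(\H_3;H)}\le1.
$$
\item[b)] We have $\phi(x)=\phi_0$ if $\norm x\le R$. On each ball of $V$, the map $\phi-\phi_0$ is a $C^\infty$ function of finitely many modes and acts on finitely many modes.
\item[c)] For any $x\in V$, the strong solution of \eqref{NS} blows up: $\P(\tau<\infty)=1$.
\item[d)] There are two stationary weak solutions with marginal laws $\mu^+\neq\mu^-$, two sequences $N_k^\pm\to\infty$ and $C,\gamma>0$ with the following property. For any $x\in H$, any limit point $X^\pm$ in law of $(X_{N_k^\pm}(\cdot,x))_k$ satisfies
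\begin{equation}\label{EqTh}
\norm{\operatorname{Law}(X^\pm(t))-\mu^\pm}_{var}\le Ce^{-\gamma t}(1+\abs x^2),\qquad t\geq0.
\end{equation}
\end{itemize}
In particular, for every $x\in H$, uniqueness in law fails among limits of Galerkin approximations.
\end{Theorem}

\begin{Remark}[Comparison with earlier hypotheses]
Property a) gives the regularity and non degeneracy bounds of \cite{O}. That article also assumes that $\phi$ is diagonal, and both \cite{O} and \cite{DO} assume a global bound on $\phi'$. We claim neither. Exponential mixing, which is the conclusion of \cite{O}, still holds.
\end{Remark}

\begin{Remark}[Role of the nonlinearity]
If $B$ is removed, the equation with the same $\phi$ is globally well posed in $V$, since its solutions stay in $V$, where $\phi$ is locally Lipschitz. It is the nonlinearity which takes the solution out of $V$. The branching which follows is carried by the noise coefficient, and we make no claim about the continuation of the deterministic solution $U$.
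\end{Remark}

\subsection{Admissible covariances}

We set
$$
c_0=1+\Tr A^{-2},\qquad r_0=2\sqrt{c_0},\qquad \Br=\{x\in V\,|\,\norm x\le r_0\}.
$$
Without loss of generality, $\eta\le1$ and $R\geq2r_0+1$.

\begin{Definition}
A map $a=\sum_na_n$ from $H$ to the nonnegative symmetric operators on $H$ is admissible if:
\begin{itemize}
\item[i)] each $a_n$ is $C^\infty$, and $a_n(x)=P_Ma_n(P_Mx)P_M$ for some $M=M(n)$;
\item[ii)] $\sum_n\sup_x\Tr(A^{1+\eps}a_n(x))\le\eta^2$;
\item[iii)] $a_n(x)=0$ for $\norm x\le R_n$, where $R_n\geq R$ and $R_n\to\infty$.
\end{itemize}
To such a map we associate, with $\alpha=(1+\eps)/2$,
$$
\phi(x)=A^{-\alpha}\left(A^{\alpha}(A^{-3}+a(x))A^{\alpha}\right)^{1/2}.
$$
\end{Definition}

\begin{Lemma}\label{LemPhi}
This map $\phi$ is continuous and satisfies a) and b) of Theorem \ref{Th}. Moreover $\phi\phi^*=A^{-3}+a$ and $\Tr(A\phi\phi^*)\le c_0$.
\end{Lemma}

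\begin{proof}
The last sentence is immediate. The series $\sum A^\alpha a_nA^\alpha$ converges uniformly in trace norm. Continuity and the first bound in a) follow from the inequality $|S^{1/2}-T^{1/2}|^2_{\mathcal L_2}\le\Tr\abs{S-T}$ of \cite{PS}. The operator $\phi(x)$ is injective and $|\phi_0h|\le|\phi(x)^*h|$ for all $h$. By duality, its range contains $\H_3$ and $|\phi(x)^{-1}h|\le\norm h_3$. On a ball of $V$, only finitely many $a_n$ are nonzero. Since the square root is smooth on positive definite matrices, b) follows.
\end{proof}

The generator of \eqref{Gal} is
$$
L_N^aF(x)=-(Ax+P_NB(x),DF(x))+\tfrac12\Tr\left(P_N(A^{-3}+a(x))P_ND^2F(x)\right).
$$

\section{Estimates which are uniform in the approximation}

In this section $a$ is any admissible map, and \emph{constants depend neither on $a$ nor on $N$}. We prove a version of the mixing result of \cite{O}, together with some estimates needed later.

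\begin{Proposition}\label{PropMix}
For $N<\infty$, equation \eqref{Gal} has a unique invariant measure $\mu_N$. It satisfies $\int\norm x^2d\mu_N\le c_0/2$ and
$$
\norm{\operatorname{Law}(X_N(t,x))-\mu_N}_{var}\le Ce^{-\gamma t}(1+\abs x^2).
$$
\end{Proposition}

\subsection{A priori estimates}

We write $X=X_N(\cdot,x)$. When $N=\infty$, the estimates concern times before $\tau$, and they are obtained by stopping on large spheres of $V$. It\^o's formula for $\abs X^2$ gives, for any bounded stopping time $\sig$ and any $p\geq2$,
\begin{equation}\label{En}
\begin{gathered}
\E\abs{X(t)}^2\le e^{-2t}\abs x^2+\frac{c_0}2,\qquad
2\,\E\int_0^\sig\norm X^2dt\le\abs x^2+c_0\E\sig,\\
\E\sup_{[0,T]}\abs X^p\le C_p(1+\abs x+T)^p.
\end{gathered}
\end{equation}
We have $\norm{P_M(Ax+B(x))}\le CM^4(1+\abs x^2)$. By the Burkholder--Davis--Gundy inequality, for $h\le1$ and any stopping time $\sig\le T$,
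\begin{equation}\label{Mod}
\E\sup_{s\le h}\norm{P_M(X(\sig+s)-X(\sig))}^p\le C_p(1+\abs x+T)^{2p}\left(M^4h+\sqrt h\right)^p.
\end{equation}

\subsection{Comparison with a reference solution}

We fix once and for all $x_0$ such that $\norm{x_0}_2\le1/4$ and $(x_0,e_i)\neq0$ for all $i$.

\begin{Lemma}\label{LemComp}
There exist $t_0\in(0,1)$ and $c_1>0$ such that, for $N\le\infty$, the event
$$
\Omega_0=\left\{\norm{X_N(t,x_0)}_2\le1\text{ for all }t\le t_0\right\}
$$
has probability at least $1/2$, and, for $x\in\Br$ and $g:H\to[0,1]$ measurable,
$$
\E\,g(X_N(t_0,x))\geq c_1\left(\E\,1_{\Omega_0}\,g(X_N(t_0,x_0))\right)^2.
$$
\end{Lemma}

\begin{proof}
Let $X=X_N(\cdot,x_0)$ and let $\sig$ be the minimum of $t_0$ and the exit time of $X$ from the unit ball of $\H_2$. Before $\sig$, the noise is additive. The stochastic convolution of $\phi_0$ is continuous in $\H_2$, and by \eqref{B} the nonlinear term in Duhamel's formula is at most $C\sqrt{t_0}$ in $\H_2$. So $\P(\Omega_0)\geq1/2$ if $t_0$ is small.

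Let $\chi:[0,t_0]\to[0,1]$ be smooth, equal to $1$ on $[0,t_0/2]$ and to $0$ at $t_0$. On $[0,\sig]$ we solve
$$
v'+Av+P_N\left(B(X,v)+B(v,X)+\chi B(v)\right)=0,\qquad v(0)=P_Nx.
$$
Then
$$
\frac d{dt}\norm v^2+\norm v_2^2\le C(\norm v^2+\norm v^6),\qquad
\frac d{dt}\norm v_2^2+\norm v_3^2\le C(1+\norm v_2^2)\norm v_2^2.
$$
For $t_0$ small, the first inequality gives $\norm v\le2r_0$ and $\int_0^\sig\norm v_2^2\le C$. We apply Gronwall's lemma to the second one, from a time in $[0,t_0/2]$ at which $\norm v_2^2\le2C/t_0$. This gives a deterministic bound on $\int_0^\sig\norm{\chi'v}_3^2dt$.

On $[0,\sig]$, the process $X+\chi v$ has norm at most $R$ in $V$. It solves \eqref{Gal} from $x$, with $W$ replaced by
$$
\widetilde W=W+\int_0^{\cdot\wedge\sig}A^{3/2}\chi'v\,dt.
$$
On $\Omega_0$, it equals $X$ at time $t_0$. By Girsanov's theorem, $\widetilde W$ is a cylindrical Wiener process under a probability $\widetilde\P$ such that $\widetilde\E(d\P/d\widetilde\P)^2\le C$. We conclude by the Cauchy--Schwarz inequality and $g^2\le g$.
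\end{proof}

\begin{proof}[Proof of Proposition \ref{PropMix}]
Let $\abs x,\abs{x'}\le L$. By \eqref{En}, there are $T_L$ and a time $t\in[T_L,T_L+1]$ at which both solutions satisfy $\E\norm{X(t)}^2\le2c_0$. Each of them is then in $\Br$ with probability at least $1/2$.

Let $\Gamma$ be a Borel set. Either $g=1_\Gamma$ or $g=1-1_\Gamma$ satisfies $\E\,1_{\Omega_0}g(X_N(t_0,x_0))\geq1/4$. By Lemma \ref{LemComp}, the laws of the two solutions at time $t+t_0$ are therefore at distance at most $1-c_1/32$. The same holds at time $T_L+2$.

Thus the level sets of the Lyapunov function $\abs x^2$ are small sets, uniformly in $a$ and $N$. Harris' theorem \cite{HMS} gives uniqueness and exponential convergence, with constants which depend only on these bounds. The moment bound follows from \eqref{En}.
\end{proof}

\subsection{Reaching a given state}

\begin{Lemma}\label{LemReach}
Let $x_*\in H$ be a trigonometric polynomial, $r_*=2\norm{x_*}+2$ and $\varrho>0$. There exist $t_1\in(0,1)$ and $p_1>0$ such that, if $x_*\in P_NH$ and $\norm x\le1$,
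$$
\P\Big(\sup_{[0,t_1]}\norm{X_N(\cdot,x)}\le r_*,\ \norm{X_N(t_1,x)-x_*}\le\varrho\Big)\geq p_1.
$$
\end{Lemma}

\begin{proof}
Let $e=X_N-x_*$, stopped when $\norm e=\norm{x_*}+2$. We add the drift $-M^2P_Me$ by a Girsanov transform. The shift is bounded in terms of $M$ and $x_*$, because $|\phi^{-1}h|\le\norm h_3$. Under the new probability, \eqref{B} and the inequality $\norm e_2^2+2M^2\norm{P_Me}^2\geq M^2\norm e^2$ give
$$
d\norm e^2+M^2\norm e^2dt\le C\,dt+d\mathcal M,\qquad d\langle\mathcal M\rangle\le C\,dt,
$$
where $\mathcal M$ is a martingale and $C$ does not depend on $M$. We choose $t_1$ so that stopping occurs before $t_1$ with probability at most $1/4$. We then choose $M$ so that $r_*^2e^{-M^2t_1}+CM^{-2}\le\varrho^2/4$. The event has new probability at least $1/2$, and we conclude by the Cauchy--Schwarz inequality.
\end{proof}

\section{A noise which follows the singular solution}

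This section is devoted to the following result, which is the source of the blow-up.

\begin{Proposition}\label{PropTrack}
There exist an admissible map $a^1=\sum a_n$, a trigonometric polynomial $x_*\in H$, a number $\varrho>0$ and an open set $\Or\subset V$ such that:
\begin{itemize}
\item[i)] $\sum_n\sup\Tr(A^{1.01}a_n)\le\eta^2/2$, and for each $M$ we have $P_Ma_n=0$ for $n$ large;
\item[ii)] $\Or$ is bounded in $H$, and for each $L$ there are $M$ and $r$ such that $x\in\Or$ and $\norm x\geq r$ imply $\norm{P_Mx}\geq L$;
\item[iii)] for each $r$, if $N\le\infty$ is large enough, $x\in P_NH$ and $\norm{x-x_*}\le\varrho$, then with probability at least $1/2$ the solution $X_N(\cdot,x)$ associated to $a^1$ reaches $\{\norm\cdot\geq r\}$ before time $1$ without leaving $\Or$.
\end{itemize}
\end{Proposition}

\subsection{Bounds on the singular solution}

We call \emph{stage $n$} the interval $I_n=[1-4^{-n},1-4^{-n-1}]$. To this stage we attach
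$$
K=2^n,\qquad\Lambda=K^{1.023},\qquad m=K^{0.24},\qquad\beta=K^{-2.28}.
$$
We only use stages $n\geq n_0$, where $n_0$ is large. We show in the appendix that, for $t\in I_n$,
\begin{equation}\label{BoundU}
\abs U_\infty+\abs{\nabla U}_3\le C\Lambda,\qquad
\norm U+\big|\abs\xi\nabla^2U\big|_2\le CK^{0.534}.
\end{equation}

We now replace $U$ by $\sum_j\chi_j(t)P_{N_j}U(t)$, where $(\chi_j)$ is a smooth locally finite partition of unity on $[0,1)$ with compact supports. If the $N_j$ are large enough, the error $e$ satisfies
$$
\norm e_4+\norm{\partial_te}\le(1-t)/(1+\norm U_2).
$$
Then \eqref{BoundU} still holds, $U$ is bounded in $H$, $U(1)$ is unchanged, and the new force $f$ is bounded in $V$. On each stage, $U$ now takes its values in some $P_MH$. Since $U(1)\notin V$,
\begin{equation}\label{Rough}
\lim_{M\to\infty}\lim_{t\to1}\norm{P_MU(t)}=\infty,\qquad\text{and so}\qquad\lim_{t\to1}\norm{U(t)}=\infty.
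\end{equation}

\subsection{A family of Lyapunov functions}

Let $S_t=\Sigma((1-t)^4A)$, where $\Sigma:\R^+\to[0,1]$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. On stage $n$, this operator has finite rank and is the identity on $P_{K^4}H$.

For $z=(n,t,\theta)$ with $t\in I_n$ and $\theta\in\T^3$, and for $x\in V$, we set
$$
w=x-U(t,\cdot-\theta),\qquad y=S_tQ_mw,\qquad s=\norm y^2,
$$
$$
F_z(x)=(1-t)^{-0.26}(\beta+s)^{1/4}+\norm w^2+(1-t)^{0.001}.
$$

\begin{Lemma}\label{LemLyap}
There is $C_*$ such that the following holds for $n_0$ large, with $L=C_*\Lambda$ and $v=v_z(x)=LP_{2L}Q_mw$. Let $N\le\infty$ be large enough, depending on $n$, and let $x\in P_N\H_2$ satisfy $F_z(x)\le1$. Then $\norm v_{1.01}^2\le K^{-0.01}$ and, for some $b\in\R^3$,
\begin{equation}\label{EqLyap}
\partial_tF_z(x)+b\cdot\nabla_\theta F_z(x)+L_N^0F_z(x)+\tfrac12D^2F_z(x)(v,v)\le-1.
\end{equation}
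The bound on $v$ holds for every $x\in V$ with $F_z(x)\le1$.
\end{Lemma}

\begin{proof}
From $F_z(x)\le1$ we get $\norm w\le1$ and $\norm y\le K^{-1.04}$. For $n_0$ large, $v=LP_{2L}y$. Hence $\norm v_{1.01}\le C\Lambda^{1.01}K^{-1.04}\le CK^{-0.006}$, which gives the bound on $v$.

Let $g=\frac14(1-t)^{-0.26}(\beta+s)^{-3/4}$ be the derivative of $F_z$ with respect to $s$. Then
\begin{equation}\label{g}
g\le K^{2.23},\qquad g\sqrt s\le K^{1.09},\qquad g\beta\le K^{-0.05}.
\end{equation}

\emph{The drift.} We write $w=w_0+u$ with $w_0=P_mw$, and we choose $b=w_0(\theta)$. A dot denotes the derivative along $\dot t=1$, $\dot\theta=b$, $\dot x=-Ax-B(x)$. For $N$ large we have $DF_z(x)\in P_NH$, so the first order terms of \eqref{EqLyap} add up to $\dot F_z$. Writing $U$ and $f$ for their translates, we have $\dot w=-Aw-R_1-R_2$, where
\begin{align*}
R_1&=f+\pi\left((U+w_0,\nabla)w_0+(w_0-b,\nabla)U\right),\\
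R_2&=\pi\left((U+w_0,\nabla)u+(u,\nabla)(U+w_0)+(u,\nabla)u\right).
\end{align*}
Bernstein's inequalities give
$$
\abs{w_0}_\infty+\abs{\nabla w_0}_3\le Cm^{1/2},\qquad
\abs{\nabla w_0}_\infty+|\nabla^2w_0|_3\le Cm^{3/2}.
$$
In particular $\abs{w_0(\xi)-b}\le Cm^{3/2}\abs{\xi-\theta}$, which is the reason for the choice of $b$. By \eqref{BoundU} and the embedding $V\subset L^6$,
$$
\norm{R_1}\le Cm^{3/2}K^{0.534}=CK^{0.894},\qquad
\abs{R_2}\le C\Lambda\norm u+C\norm u_{3/2}.
$$
The field $u-y$ only has frequencies above $K^4$. Hence, by interpolation,
$$
\abs{R_2}+|(\partial_tS_t)w|\le C\Lambda\norm y+\tfrac14\norm y_2+CK^{-2}\norm w_2.
$$
We use Young's inequality, together with $\norm y_2\le\norm w_2$ and $\Lambda\norm y\le1$. For $n_0$ large we obtain
\begin{align*}
\dot s&\le-\norm y_2^2+C\Lambda^2s+CK^{0.894}\sqrt s+CK^{-4}\norm w_2^2,\\
(\norm w^2)^{\displaystyle\cdot}&\le-\norm w_2^2+CK^{0.894}.
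\end{align*}
By \eqref{g}, the term $CgK^{-4}\norm w_2^2$ is absorbed by $-\norm w_2^2$. The derivative of the factor $(1-t)^{-0.26}$ contributes at most $CK^2g(\beta+s)$.

\emph{The additive noise.} For any $h\in V$,
\begin{equation}\label{Hess}
\tfrac12D^2F_z(x)(h,h)=\norm h^2+g\norm{S_tQ_mh}^2-\frac{3g}{2(\beta+s)}(Ay,S_tQ_mh)^2.
\end{equation}
The trace term in $L_N^0F_z$ is thus at most $\Tr A^{-2}+g\Tr(A^{-2}Q_m)\le CK^{1.99}$, since $\Tr(A^{-2}Q_m)\le C/m$. Using \eqref{g} again, the first three terms of \eqref{EqLyap} are bounded by
$$
g\left(C_1\Lambda^2s-\norm y_2^2\right)+CK^{1.996}-10^{-3}K^{1.998},
$$
where $C_1$ does not depend on $C_*$.

\emph{The additional noise.} Let $s'=\norm{P_{2L}y}^2$. Then $s'=(\beta+s)-q$ with $q=\beta+\norm{Q_{2L}y}^2$, and
$$
s'-\frac{3s'^2}{2(\beta+s)}\le-\frac{\beta+s}2+2q\le-\frac s2+2\beta+\frac{\norm y_2^2}{2L^2}.
$$
By \eqref{Hess} and \eqref{g},
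$$
\tfrac12D^2F_z(x)(v,v)\le g\left(-\tfrac12L^2s+\tfrac12\norm y_2^2\right)+CK^{1.996}.
$$
We choose $C_*^2=2C_1$. The left side of \eqref{EqLyap} is then at most $CK^{1.996}-10^{-3}K^{1.998}$, which is less than $-1$ for $n_0$ large.
\end{proof}

\subsection{Construction of the covariance}

For $x\in V$ we set
$$
\Psi(x)=1\wedge\inf_zF_z(x),\qquad\Or=\{\Psi<1\}.
$$
Each point of $\Or$ is within distance $1$, in $V$, of a translate of some $U(t)$. Hence ii) follows from \eqref{Rough}.

Let $x_*=U(1-4^{-n_0})$. We have $\Psi(x_*)\le1/8$ for $n_0$ large. We choose $\varrho$ such that $\Psi(x)\le1/4$ whenever $\norm{x-x_*}\le\varrho$.

Let $\rho_n=1+\max\{\norm{U(t)}\,|\,t\le1-4^{-n-1}\}$. By \eqref{Rough}, we can choose $n'>n$ and then $M_n$ with the two following properties.
\begin{itemize}
\item[(A)] If $z$ has stage at least $n'$ and $\norm{P_{M_n}x}\le\rho_n+1$, then $F_z(x)\geq1$.
\item[(B)] If $z$ has stage less than $n'$, then
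$$
F_z(x)=F_z(P_{M_n}x)+\norm{Q_{M_n}x}^2,\qquad v_z(x)=v_z(P_{M_n}x)\in P_{M_n}H.
$$
\end{itemize}
For (A) we require $\norm{P_{M_n}U(t)}\geq\rho_n+2$ on the stages from $n'$ on. For (B) we enlarge $M_n$.

It follows that $\Psi$ is continuous on $V$, and that for $x\in\Or$ the minimizers of $z\mapsto F_z(x)$ form a nonempty compact set. Let $z(x)$ be the first of them in lexicographic order, with $\theta\in[0,2\pi]^3$. This defines a Borel map. At the right end of $I_n$, passing to stage $n+1$ strictly decreases $F_z$, because $\beta$ decreases and $m$ increases. So a minimizer is never at such an end point, and
\begin{equation}\label{Min}
\partial_tF_z(x)\geq0,\qquad\nabla_\theta F_z(x)=0\qquad\text{at }z=z(x).
\end{equation}

We set $a_n^*(x)=v_{z(x)}(x)\otimes v_{z(x)}(x)$ if $x\in\Or$ and $z(x)$ has stage $n$, and $a_n^*(x)=0$ otherwise. Then
$$
a_n^*(x)=a_n^*(P_{M_n}x)\qquad\text{for }x\in\Or.
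$$
Indeed, if $\norm{P_{M_n}x}\le\rho_n+1$, then $x$ and $P_{M_n}x$ have the same minimizers by (A) and (B). Otherwise both sides vanish.

We mollify $a_n^*$ on the finite dimensional space $P_{M_n}H$, at a scale less than $1$ in $V$, and we compose with $P_{M_n}$. This defines $a_n$. We have $\Tr(A^{1.01}a_n)\le2^{-0.01n}$ and $P_ma_n=0$. Moreover $a_n(x)=0$ if $\norm x\le\min_{I_n}\norm U-2$. For $n_0$ large, $a^1=\sum_{n\geq n_0}a_n$ is therefore admissible and satisfies i), whatever the scales of mollification.

To choose these scales, we use Krylov's estimate \cite[Chapter 2]{Kr}. Let $Y$ be an It\^o process in $\R^d$. Assume that, up to a stopping time $\sig\le1$, its drift and covariance are bounded and its covariance is uniformly positive definite. Then
\begin{equation}\label{Kry}
\E\int_0^\sig\abs{h(Y(t))}dt\le C\abs h_{L^{d+1}(\R^d)},
\end{equation}
where $C$ only depends on $d$ and on these bounds.

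Since $\Or$ is bounded in $H$, this applies to $P_{M_n}X_N$ for $N\geq M_n$, as long as $X_N\in\Or$. The constant does not depend on $N$ or on the admissible covariance. At a point $x\in\Or$ where $a_n\neq a_n^*$, we have $\norm{P_{M_n}x}\le\rho_n+1$. Then $z(x)$ has stage less than $n'$, so $D^2F_{z(x)}$ is bounded on $P_{M_n}H$ by a constant depending on $n$. Finally, the mollifications converge to $a_n^*$ in every $L^p(P_{M_n}H)$ with $p<\infty$. We can thus fix the scale so that
\begin{equation}\label{Err}
\E\int_0^\sig\abs{\Tr\left((a_n-a_n^*)(X_N)\,D^2F_{z(X_N)}(X_N)\right)}dt\le2^{-n-2}
\end{equation}
whenever $N\geq M_n$, $\sig\le1$ and $X_N\in\Or$ on $[0,\sig)$.

\subsection{Proof of Proposition \ref{PropTrack} iii)}

Let $X=X_N(\cdot,x)$ and
$$
\sig=1\wedge\inf\left\{t\,\left|\,X(t)\notin\Or\text{ or }\norm{X(t)}\geq r\right.\right\}.
$$
We may assume that $\norm x<r$. We choose $n$ with $\rho_n\geq r$. Only finitely many of the $a_k$ and $a_k^*$ are nonzero on the ball of radius $r$. We take $N$ larger than $M_n$ and than the corresponding $M_k$, and so large that Lemma \ref{LemLyap} applies to all stages less than $n'$.

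Let $\Phi$ be the minimum, on $P_{M_n}H$, of the $F_z$ of stage less than $n'$. By (A) and (B),
$$
\Psi(X)=\Phi(P_{M_n}X)+\norm{Q_{M_n}X}^2\qquad\text{on }[0,\sig].
$$
These $F_z$ have uniformly bounded Hessians, so $\Phi$ is semiconcave. It is twice differentiable almost everywhere, and the singular part of its distributional Hessian is nonpositive. At each point, $F_z$ touches $\Phi$ from above, where $z$ is the first minimizer at that point. Hence $D\Phi=DF_z$ almost everywhere, and $D^2\Phi\le D^2F_z$ in the sense of distributions.

We apply It\^o's formula to a mollification of $\Phi$, and we bound its Hessian by the mollification of $D^2F_z$. We pass to the limit by \eqref{Kry}, and we add It\^o's formula for $\norm{Q_{M_n}X}^2$. This gives
$$
\E\Psi(X(\sig))\le\Psi(x)+\E\int_0^\sig(L_N^{a^1}F_z)(X(t))\Big|_{z=z(X(t))}\,dt.
$$
If $a^1$ were replaced by $\sum a_k^*$, the integrand would be at most $-1$, by \eqref{EqLyap} and \eqref{Min}. By \eqref{Err}, the replacement costs at most $1/4$. Therefore
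$$
\P(X(\sig)\notin\Or)+\P(\sig=1)\le\E\Psi(X(\sig))+\E\sig\le\tfrac12,
$$
which is iii).\qed

\section{Transmission of the level of truncation to a fixed shell}

We now add a second term to $a^1$ in order to prove the following result. The point $x_0$, the time $t_0$ and the event $\Omega_0$ are those of Lemma \ref{LemComp}.

\begin{Proposition}\label{PropRelay}
There is $p>0$ with the following property. For any large enough integer $n_*$, there exist an admissible map $a$, a continuous function $Z:H\to[0,1]$ and two infinite sets of integers $\Nr^\pm$ such that, with $k_*=2^{n_*}$, the solutions starting from $x_0$ satisfy:
\begin{itemize}
\item[i)] for $N=\infty$, $\P(\Omega_0,\ \tau\le3)\geq p$;
\item[ii)] for $N\in\Nr^-$, $\P\left(Z(X_N(n_*^2))\le1/4\right)\le k_*^{-12}$;
\item[iii)] for $N\in\Nr^+$, with probability at least $p$, the event $\Omega_0$ occurs and $X_N$ spends a time at least $k_*^{-9}$ in $\{Z\le1/8\}$ during $[t_0,4]$.
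\end{itemize}
\end{Proposition}

\subsection{Construction of the relays}

We set
$$
k_n=2^n,\qquad\gamma_n=k_n^{8.99},\qquad h_n=n/\gamma_n.
$$
Let $E_1=\sup_\Or\abs\cdot$. By \eqref{En}, there is $E_2$ such that $\abs x\le E_1$ implies
\begin{equation}\label{E2}
\P\Big(\sup_{[0,1]}\abs{X_N(\cdot,x)}\geq E_2\Big)\le\tfrac1{100}.
\end{equation}
The thresholds below are chosen so that the stated estimates hold for \emph{every} admissible covariance. We reuse the letter $M$, and we take $r_*$ from Lemma \ref{LemReach}.

\emph{Thresholds in enstrophy.} By Proposition \ref{PropTrack} ii), there are increasing sequences $M_j$, $M_j'$ and $r_j'\geq r_j>\max(R+j,r_*)$ such that, for $x\in\Or$,
\begin{equation}\label{Gates}
\norm x\geq r_j\ \Rightarrow\ \norm{P_{M_j}x}\geq R+j+2,\qquad
\norm x\geq r_j'\ \Rightarrow\ \|P_{M_j'}x\|\geq r_j.
\end{equation}
We set $\Theta_j(x)=\|P_{M_j'}x\|^2-r_j^2$. We claim that there is $\omega_j\in(0,1/2)$ such that:
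\begin{itemize}
\item[(C)] if $N\geq M_j'$, $x\in P_NH$, $\abs x\le E_1$ and $\Theta_j(x)=0$, then with probability at least $2/5$ the process $\Theta_j(X_N)$ first reaches $2\omega_j$ at a time $\sig\le\omega_j$, and $\norm{P_{M_j}(X_N(\sig)-x)}\le1/2$.
\end{itemize}
To see this, stop at the first time $\sig'\le1$ when $\abs{\Theta_j(X_N)}=2\omega$ or $\abs{X_N}=E_2$. Before $\sig'$, the drift of $\Theta_j(X_N)$ is bounded and its diffusion coefficient is bounded below, by constants which depend only on $j$. For $\omega$ small, It\^o's formula for $\Theta_j^2$ gives $\E\sig'\le C_j\omega^2$. Hence $\E\,\Theta_j(X_N(\sig'))\geq-C_j\omega^2$. So $\P(\sig'>\omega)\le C_j\omega$, and the exit occurs at $-2\omega$ with probability at most $1/2+C_j\omega$. Now (C) follows from \eqref{E2} and \eqref{Mod}.

\emph{Thresholds in frequency.} We choose $n_1<n_2<\dots$ such that, with $H_j=\sum_{l\geq n_j}h_l$:
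\begin{itemize}
\item[(D)] if $N\geq k_{n_j}$, then $N\geq M_j'$, $x_*\in P_NH$, and Proposition \ref{PropTrack} iii) applies with $r=r_j'$;
\item[(E)] if $\abs x\le E_1$ and $\sig\le1$ is a stopping time, the probability that, on $[\sig,\sig+H_j]$, $\norm{P_{M_j}X_N}$ varies by more than $1/2$ or $\Theta_j(X_N)$ varies by more than $\omega_j$ is at most $2^{-j}/100$.
\end{itemize}
Property (E) is possible by \eqref{En} and \eqref{Mod}. We set $j(n)=j$ for $n_j\le n<n_{j+1}$.

\emph{The relays.} Let $n_*\geq n_1$ be large. For $n\geq n_*$, we choose a set $J_n$ of $k_n$ indices $i$ such that $k_{n-1}^2<\lambda_i\le k_n^2$, and we call $\Pi_n$ the corresponding projector. Given phases $\alpha_i\in[0,\pi]$, we set
$$
Y_i(x)=\sin^2\left(k_n^6(x,e_i)-\alpha_i\right)\quad(i\in J_n),\qquad
Z_n=\frac1{k_n}\sum_{i\in J_n}Y_i.
$$
A typical value of $Z_n$ is $1/2$. A small value is the signal.

Let $\chi,\psi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[1,\infty)$, $\psi=1$ on $(-\infty,1/8]$ and $\psi=0$ on $[1/4,\infty)$. Given radii $\delta_n>0$, and with $j=j(n)$, we set
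\begin{align*}
u_n(x)={}&\chi\left(\norm{P_{M_j}x}-R-j\right)\psi(Z_{n+1}(x))\\
&+1_{\{n\text{ even}\}}\,\chi\left(\Theta_j(x)/\omega_j\right)\psi\left(\abs{\Pi_{n+1}x}^2/\delta_{n+1}^2\right).
\end{align*}
The first term reacts to a signal in the next shell. The second one reacts to the absence of that shell. Finally,
$$
a^2(x)=\sum_{n\geq n_*}u_n(x)\,k_n^{-3.01}\sum_{i\in J_n}Y_i(x)\,e_i\otimes e_i,\qquad a=a^1+a^2,\qquad Z=Z_{n_*}.
$$
The term of index $n$ vanishes for $\norm x\le R+j(n)$, and its trace against $A^{1+\eps}$ is at most $2k_n^{-1/300}$. So $a$ is admissible for $n_*$ large, whatever the phases and the radii.

\subsection{Descent of the signal}

\begin{Lemma}\label{LemDown}
For $n_*$ large, the following holds for all phases and radii. Let $n\geq n_*$ be even and $N=k_n$. Let $x\in\Or\cap P_NH$ satisfy $\Theta_{j(n)}(x)=0$. Then, with probability at least $1/4$, we have $Z(X_N(\cdot,x))\le1/8$ on a subinterval of $[0,1]$ of length $k_*^{-9}$.
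\end{Lemma}

\begin{proof}
\emph{One relay.} Let $n_*\le l\le n$, $\rho=k_l^{-0.01}$, and $G(\vartheta)=(\rho+Y)^{1/4}$ with $Y=\sin^2\vartheta$. We have $\abs{G'}\le C\rho^{-1/4}$ and $\abs{G''}\le C\rho^{-3/4}$. With $q=Y/(\rho+Y)$,
$$
YG''=G\left(\tfrac12(1-2Y)q-\tfrac34(1-Y)q^2\right)\le G\left(-\tfrac14+2(1-q)\right)\le-\tfrac14G+2\rho^{1/4}.
$$
We set $D_l=k_l^{-1}\sum_{i\in J_l}(\rho+Y_i)^{1/4}$, so that $Z_l\le D_l\le2$. By Proposition \ref{PropTrack} i), the trace of $A^{-3}+a^1$ on $\Pi_lH$ is at most $Ck_l^{-2.02}$. For $\abs x\le E_2$ and $i\in J_l$, we have $\abs{(Ax+B(x),e_i)}\le Ck_l^2$. Consequently
\begin{equation}\label{EqD}
L_N^aD_l\le\gamma_l\left(-\tfrac18u_lD_l+C\rho^{1/4}\right)\qquad\text{on }\{\abs x\le E_2\}.
\end{equation}

Let $\sig_l$ be a bounded stopping time. Let $\Gamma$ be the event that $u_l(X_N)\geq1$ and $\abs{X_N}\le E_2$ on $[\sig_l,\sig_l+h_l]$. It\^o's formula for $e^{\gamma_lt/8}D_l$, stopped when one of these conditions fails, gives
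$$
\E\,1_\Gamma D_l(X_N(\sig_l+h_l))\le2e^{-l/8}+C\rho^{1/4}.
$$
After this time, the drift of $D_l$ is at most $C\gamma_l\rho^{1/4}$, whatever $u_l$ is, as long as $\abs{X_N}\le E_2$. Moreover $\gamma_lh_{l-1}\le2^9l$.

We say that relay $l$ \emph{fails} if $\Gamma$ occurs and $D_l(X_N)$ exceeds $1/8$ in the interval $[\sig_l+h_l,\sig_l+h_l+h_{l-1}]$ before $\abs{X_N}$ exceeds $E_2$. By the maximal inequality for nonnegative supermartingales, this has probability at most $Cl\,k_l^{-1/400}$. For $n_*$ large, these bounds add up to less than $1/100$, and $\sum_{l\geq n_*-1}h_l\le1/2$.

\emph{All the relays.} Let $j=j(n)$. Since $x\in\Or$ and $\norm x\geq r_j$, \eqref{Gates} gives $\norm{P_{M_i}x}\geq R+i+2$ for all $i\le j$. Let $\sig$ be the time in (C), truncated at $\omega_j$, and let $\sig_l=\sig+h_{l+1}+\dots+h_n$. By (C), (E) and \eqref{E2}, the following hold together with probability at least $2/5-3/100$:
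\begin{itemize}
\item $\abs{X_N}\le E_2$ on $[0,1]$, and no relay fails;
\item $\Theta_j(X_N)\geq\omega_j$ on $[\sig,\sig+H_j]$;
\item $\norm{P_{M_i}X_N}\geq R+i+1$ on $[\sig,\sig+H_i]$, for all $i\le j$.
\end{itemize}
We work on this event. Since $n$ is even and $\Pi_{n+1}X_N=0$, we have $u_n\geq1$ on $[\sig_n,\sig_n+h_n]$.

Assume that $u_l\geq1$ on $[\sig_l,\sig_l+h_l]$. As relay $l$ does not fail, $Z_l\le1/8$ on $[\sig_{l-1},\sig_{l-1}+h_{l-1}]$. If $l>n_*$, this interval lies in $[\sig,\sig+H_{j(l-1)}]$, so $u_{l-1}\geq1$ on it. By induction, $Z_{n_*}\le1/8$ on an interval of length $h_{n_*-1}\geq k_*^{-9}$.
\end{proof}

\subsection{Absence of false signals}

Let $X_N^1$ be the solution starting from $x_0$ with the covariance associated to $a^1$ alone. It does not depend on the phases. Let $T=n_*^2$. We denote by $\Ar_N$ the event that, for some $l\geq n_*$ and some $t\le T$ (before the blow-up time if $N=\infty$),
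$$
Z_l(X_N^1(t))\le\tfrac14,\qquad\text{or}\qquad k_l\le N\ \text{ and }\ |\Pi_lX_N^1(t)|\le\delta_l.
$$

\begin{Lemma}\label{LemFalse}
For $n_*$ large, one can choose the radii and the phases so that $\P(\Ar_N)\le k_*^{-12}$ for $N=\infty$, for infinitely many $N=k_n$ with $n$ even, and for infinitely many $N=k_n$ with $n$ odd.
\end{Lemma}

\begin{proof}
\emph{The radii.} Let $k_l\le N$ and $y=\Pi_lX_N^1$. The covariance of $y$ is $\mathcal C(X_N^1)$, where $\mathcal C=\Pi_l(A^{-3}+a^1)\Pi_l$. By Proposition \ref{PropTrack} i), $\mathcal C$ is a smooth function of finitely many modes. It is bounded and uniformly positive definite on $\Pi_lH$.

We stop when $|X_N^1|$ reaches a level $E$, and we set $\varpi=(\mathcal C(X_N^1)^{-1}y,y)$. By It\^o's formula, $\varpi$ has drift $k_l+O(\abs y)$ and quadratic variation $(4\varpi+O(\abs y^3))dt$, uniformly in $N$. The drift of $\varpi^{-1/4}$ is thus
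$$
\varpi^{-5/4}\left(-\tfrac14k_l+\tfrac58+O(\abs y)\right),
$$
which is bounded above. Since $\Pi_lx_0\neq0$, the probability that $\abs y$ reaches $\delta$ before $T$ and before stopping is at most $C(l,E,T)\sqrt\delta$. We choose $E$ by \eqref{En}, and then $\delta_l$. The second condition in $\Ar_N$, for the index $l$, then has probability at most $k_l^{-14}$.

\emph{The phases.} We take them at random, independent and uniform on $[0,\pi]$. For each $x$, Hoeffding's inequality shows that $Z_l(x)\le3/8$ has probability at most $e^{-k_l/32}$. We apply this to $x=X_N^1(t)$, for $t$ in a grid of mesh $k_l^{-16}$ in $[0,T]$.

We have $\abs{Z_l(x)-Z_l(x')}\le k_l^6\norm{P_{k_l}(x-x')}$. By \eqref{Mod}, the probability that $Z_l(X_N^1)$ varies by $1/8$ or more in a given step of the grid is at most $C_p(T^2k_l^{-2})^p\le C_pk_l^{-p}$. We take $p=40$. For $n_*$ large, the first condition in $\Ar_N$, for the index $l$, has averaged probability at most
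$$
2Tk_l^{16}\left(e^{-k_l/32}+Ck_l^{-40}\right)\le k_l^{-14}.
$$
Summing over $l$, the average of $\P(\Ar_N)$ over the phases is at most $4k_*^{-14}$, for every $N$. By Fatou's lemma, there is one choice of the phases for which
$$
\P(\Ar_\infty)+\liminf_{n\text{ even}}\P(\Ar_{k_n})+\liminf_{n\text{ odd}}\P(\Ar_{k_n})\le12k_*^{-14}<k_*^{-12}.
$$
This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{PropRelay}}

We fix the radii and the phases of Lemma \ref{LemFalse}. Let $\Nr^+$ and $\Nr^-$ be the sets of levels $k_n\geq k_*$ which it provides, with $n$ even and $n$ odd respectively. Let $p_1$ be given by Lemma \ref{LemReach}, for the $x_*$ and $\varrho$ of Proposition \ref{PropTrack}. We set $p=p_1/32$, which does not depend on $n_*$, and we assume that $k_*^{-12}\le4p$.

For $N<\infty$, we may write \eqref{Gal} with the symmetric square root of the projected covariance, which does not change the laws. By pathwise uniqueness, $X_N$ and $X_N^1$ then coincide as long as $P_Na^2(X_N^1)P_N=0$. The same is true for $N=\infty$.

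Assume first that $N=\infty$ or $N\in\Nr^-$. Outside $\Ar_N$, all the $u_l(X_N^1)$ with $k_l\le N$ vanish up to time $T$, so that $X_N=X_N^1$. This gives ii). By Lemmas \ref{LemComp} and \ref{LemReach}, Proposition \ref{PropTrack} iii) with $r\to\infty$ and the Markov property, the probability that $\Omega_0$ occurs and $X_\infty^1$ blows up before time $3$ is at least $p_1/4=8p$. This gives i).

Assume now that $N=k_n\in\Nr^+$. Let $j=j(n)$ and let $\sig$ be the first time at which $\Theta_j(X_N^1)=0$. The same three results apply with $r=r_j'$, by (D). With probability at least $8p$, the event $\Omega_0$ occurs, $\|X_N^1\|\le r_*<r_j$ up to time $t_0+t_1$, and then $\|X_N^1\|$ reaches $r_j'$ within $\Or$ before time $3$. In that case \eqref{Gates} shows that $t_0<\sig\le3$ and $X_N^1(\sig)\in\Or$.

Outside $\Ar_N$, we have $X_N=X_N^1$ up to $\sig\wedge T$. So the same event has probability at least $4p$ for $X_N$. We obtain iii) from the strong Markov property at $\sig$ and Lemma \ref{LemDown}.\qed

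\section{Proof of Theorem \ref{Th}}

Let $a$ be given by Proposition \ref{PropRelay}, with $n_*$ to be fixed below, and let $\phi$ be the associated coefficient. Properties a) and b) follow from Lemma \ref{LemPhi}.

\emph{Blow-up.} Let $\P_x$ refer to the strong solution starting from $x$. By Proposition \ref{PropRelay} i), Lemma \ref{LemComp} and the Markov property,
$$
\P_x(\tau\le3)\geq c_1p^2\qquad\text{for }x\in\Br.
$$
Since $2r_0^2>c_0$, the second estimate in \eqref{En} shows that, from any $x\in V$, the solution almost surely enters $\Br$ or blows up. Let $q=\sup_{x\in V}\P_x(\tau=\infty)$. The strong Markov property gives
$$
q\le\sup_{x\in\Br}\P_x(\tau=\infty)\le(1-c_1p^2)\,q.
$$
Hence $q=0$, which is c).

\emph{Two equilibria.} Let $g=\psi\circ Z$. For $N\in\Nr^-$, Proposition \ref{PropRelay} ii) and Proposition \ref{PropMix} give
\begin{equation}\label{Minus}
\int g\,d\mu_N\le2^{-12n_*}+2Ce^{-\gamma n_*^2}.
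\end{equation}
For $N\in\Nr^+$, consider the stationary solution of \eqref{Gal}. It starts in $\Br$ with probability at least $1/2$. By Lemma \ref{LemComp} and Proposition \ref{PropRelay} iii), it then spends a time at least $2^{-9n_*}$ in $\{g=1\}$ before time $4$, with conditional probability at least $c_1p^2$. Therefore
\begin{equation}\label{Plus}
\int g\,d\mu_N=\frac14\,\E\int_0^4g(X_N(t))\,dt\geq\frac{c_1p^2}8\,2^{-9n_*}.
\end{equation}
The constants $C$, $\gamma$, $c_1$ and $p$ do not depend on $n_*$. We fix $n_*$ so large that the right side of \eqref{Plus} exceeds that of \eqref{Minus}.

The measures $\mu_N$ are tight in $H$. We extract sequences $N_k^\pm\in\Nr^\pm$ along which the stationary solutions of \eqref{Gal} converge to stationary weak solutions, and $\mu_{N_k^\pm}$ converges weakly to their marginal law $\mu^\pm$. Since $g$ is bounded and continuous, $\int g\,d\mu^+>\int g\,d\mu^-$. Hence $\mu^+\neq\mu^-$.

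Finally, we test the estimate of Proposition \ref{PropMix} against continuous functions from $\H_{-3}$ to $[0,1]$, and we pass to the limit along a subsequence which converges to $X^\pm$. These functions determine the total variation distance, so \eqref{EqTh} follows. The laws of $X^+(t)$ and $X^-(t)$ thus differ for large $t$, for every $x\in H$.\qed

\appendix

\section{Proof of \eqref{BoundU}}

Let $t\geq1/2$, $d=\abs\xi+\sqrt{1-t}$ and $\ell=c\,d^{1+\kappa}$, where $c$ is so small that $\ell\le d/2$ and $\ell^2\le1/2$. By Theorem \ref{ThU}, the field
$$
u(s,\zeta)=\ell\,U(t+\ell^2s,\xi+\ell\zeta),\qquad-1<s\le0,\quad\abs\zeta<1,
$$
is bounded uniformly in $(t,\xi)$. It solves the Navier--Stokes equations with a force $\tilde f$ which is uniformly bounded together with its space derivatives. Its vorticity satisfies
$$
\partial_s\omega-\Delta\omega=\operatorname{curl}\tilde f-\operatorname{curl}\operatorname{div}(u\otimes u),
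$$
and is bounded in $L^\infty_sW^{-1,\infty}_\zeta$. Interior estimates for the heat equation bound $\omega$ in $L^p$ on a smaller cylinder, for every $p<\infty$. Serrin's argument \cite{Se} then bounds all the space derivatives of $u$ at $(0,0)$. In other words,
$$
|\nabla^jU(t,\xi)|\le C_j\,d^{-(1+\kappa)(j+1)}.
$$
For $t\in I_n$ we have $d\geq\abs\xi+1/(2K)$. Integrating in $\xi$, we obtain
$$
\abs U_\infty+\abs{\nabla U}_3\le CK^{1+2\kappa},\qquad
\abs{\nabla U}_2+\big|\abs\xi\nabla^2U\big|_2\le CK^{1/2+3\kappa}.
$$
Since $2\kappa<0.023$ and $3\kappa<0.034$, this gives \eqref{BoundU}.

\end{document}
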